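# The maximal number of solutions of a Thue equation

Claude

*Autonomous unpublished manuscript*

## 1. Introduction

By a theorem of Thue, an irreducible binary form of degree at least three takes the values $\pm1$ at only finitely many integer points. The number of these points is known to be at most a constant multiple of the degree. Our purpose is to determine the best constant for large degrees. It turns out to be 1.

Throughout, a *form* is a binary form $F\in\mathbb Z[x,y]$ of degree $n\ge3$, irreducible over $\mathbb Q$. We denote by $r$ the number of real roots of $F(x,1)$ and by $s$ the number of pairs of non-real roots, so that $n=r+2s$. Put
$$N(F,b)=\tfrac12\,\#\{(x,y)\in\mathbb Z^2:\ \gcd(x,y)=1,\ |F(x,y)|\le b\},\qquad N(F)=N(F,1).$$
Thus opposite solutions are counted as one.

Evertse [10] bounded $N(F)$ in terms of $n$ alone. Bombieri and Schmidt [4] proved that
$$n\le\max\{N(F):\deg F=n\}\le215\,n$$
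for large $n$. We know of no smaller constant in the literature that is valid for all forms.

More is known if the discriminant is large in terms of $n$. In that case Evertse and Győry [12] obtained the bound $6n$ for $n>400$, and Akhtari [1] obtained $9r+4s$ for $n\ge5$. Recently Chudnovsky [6], also for large discriminants, proved $N(F)\le s+2$ when $r=0$. He deduced $N(F)\le2r+s+2$ for $n\ge23$ from an $abc$ inequality for number fields, and conjectured the bound $2r+s+1$ for $n\ge4$. For sharp results on cubic and quartic forms see [7].

We make no assumption on the discriminant and use no unproved hypothesis.

**Theorem 1.** *Let $\varepsilon>0$ and $K\ge1$. Every form of degree $n\ge n_0(\varepsilon,K)$ satisfies*
$$N(F)\le N(F,K^n)\le r+s+\varepsilon n.$$
*For all $r,s$ with $r+2s\ge3$ there is a form with $N(F)\ge r+s$. Consequently*
$$\max\{N(F):\deg F=n\}=n+o(n).$$

In Section 2 we use the product of the differences of the roots to show that all but $o(n)$ solutions are extremely close to a root. The main difficulty is that a root can have two such solutions near it. The next theorem says that this is rare. Here $h$ is the absolute logarithmic Weil height.

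**Theorem 2.** *For every $\delta>0$ there is a constant $C=C(\delta)$ with the following property. Let $\alpha$ be an algebraic number of degree $n\ge C$, and put $\lambda(v)=h(v)+h(\alpha)+1$. Then there is a set $E$ of at most $C$ rational numbers such that, for every conjugate $\gamma$ of $\alpha$, the inequality*
$$|v-\gamma|\le e^{-\delta n\lambda(v)}\tag{1.1}$$
*has at most one solution $v\in\mathbb Q\setminus E$.*

The proof of Theorem 1 does not give a useful estimate for the term $o(n)$. Unless all the roots are real, a different and much shorter argument gives an explicit one.

**Theorem 3.** *If $s\ge1$, then for every odd prime $p$ we have*
$$N(F)\le r+s+p+\frac{r+s-1}{p-2}.$$
*In particular, $N(F)\le r+s+3\sqrt n+4$.*

Theorems 1 and 3 give Chudnovsky's conjectured inequality, for all discriminants, whenever $n$ is large and $r\ge3\sqrt n+3$. We cannot decide whether the error terms are needed at all.

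**Problem 1.1.** Is $N(F)-r-s$ bounded from above by an absolute constant?

## 2. Arbitrary forms

Here we deduce Theorem 1 from Theorem 2.

The lower bound comes from a mixture of the familiar examples for $s=0$ and $r=0$ (see [4], [6]). For a large prime $a$ let
$$F(x,y)=y^n+a\prod_{j=1}^{r}(x-jy)\prod_{j=r+1}^{r+s}(x-jy)^2 .$$
Eisenstein's criterion applies to $F(1,y)$, and $F(j,1)=1$ for $1\le j\le r+s$. The polynomial $F(x,1)$ has exactly one root near each $j\le r$, which must be real. It has two roots near each $j>r$, and these are not real, since $F(x,1)\ge1$ for real $x\ge r$.

For the upper bound let $n\ge30$, and write
$$F(x,y)=a\prod_{k=1}^n(x-\alpha_ky),\qquad M(F)=|a|\prod_{k=1}^n\max(1,|\alpha_k|).$$
We may assume that the coefficients of $F$ are coprime, and that $M(F)$ is minimal among the forms equivalent to $F$ under $GL_2(\mathbb Z)$. Put $\mu=h(\alpha_1)+1$ and $\lambda(v)=h(v)+\mu$. Then $\log M(F)=n(\mu-1)$.

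The discriminant is a nonzero integer, and $\log^+|\alpha_k-\alpha_l|\le\log2+\log^+|\alpha_k|+\log^+|\alpha_l|$. Hence
$$\sum_{k\ne l}\log^+\frac1{|\alpha_k-\alpha_l|}\le(2n-2)\log M(F)+n(n-1)\log2\le2n^2\mu.\tag{2.1}$$
For a rational number $v=x/y$ in lowest terms, $y\ge1$, define
$$t_k(v)=\log^+\frac1{2y^2|v-\alpha_k|},\qquad S(v)=\sum_{k=1}^nt_k(v).$$

**Lemma 2.1.** *We have*
$$\sum_{v\in\mathbb Q}\ \sum_{k\ne l}\min\bigl(t_k(v),t_l(v)\bigr)\le2n^2\mu.$$

*Proof.* Fix $k\ne l$ and put $\rho(v)=\max(|v-\alpha_k|,|v-\alpha_l|)$. The minimum is positive only if $\rho(v)<1/(2y^2)$, and then it equals the integral of $du/u$ over the interval $\bigl(\rho(v),1/(2y^2)\bigr)$.

If $v=x/y$ and $v'=x'/y'$ are two such numbers and $y\le y'$, then
$$\frac1{yy'}\le|v-v'|\le\rho(v)+\rho(v')<\rho(v)+\frac1{2yy'}.$$
So $\rho(v)>1/(2y'^2)$, and the two intervals are disjoint. All the intervals lie between $|\alpha_k-\alpha_l|/2$ and $1/2$. The sum over $v$ is therefore at most $\log^+(1/|\alpha_k-\alpha_l|)$, and we apply (2.1). ∎

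**Lemma 2.2.** *For every $v=x/y$ as above,*
$$S(v)+\log|F(x,y)|\ge n\Bigl(\frac{\lambda(v)}{2000}-2\Bigr).$$

*Proof.* We first use the minimality of $M(F)$, as Bombieri and Schmidt [4] did. Choose integers $x',y'$ with $|xy'-x'y|=1$ and $|y'|\le y/2$. The form $F(xX+x'Y,\,yX+y'Y)$ has leading coefficient $F(x,y)$, and the absolute values of its roots are
$$\Bigl|\frac{x'-\alpha_ky'}{x-\alpha_ky}\Bigr|\le\frac12+\frac1{y^2|v-\alpha_k|}\le\frac52\,e^{t_k(v)}.$$
Thus $n(\mu-1)\le\log|F(x,y)|+S(v)+n$. This proves the lemma if $\lambda(v)\le2000\mu$.

Suppose now that $h(v)>1999\mu$, and put $H=e^{h(v)}=\max(|x|,y)$. Then $\log(H^{1/4}/2)\ge499\mu$. Let $j$ be the number of roots satisfying $|x-\alpha_ky|<H^{1/2}$. We claim that $j\le n/10$.

If $y\ge H^{3/4}$, these roots are within $2H^{-1/4}$ of each other. By (2.1) we get $499j(j-1)\le2n^2$, so $j\le1+n/15\le n/10$. If $y<H^{3/4}$, then $|x|=H$, and each of these roots has absolute value at least $H^{1/4}/2$. Hence $499\mu j\le\log M(F)\le n\mu$, and the claim holds again.

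For these $j$ roots we use the bound $|x-\alpha_ky|\ge e^{-t_k(v)}/(2H)$. We obtain
$$S(v)+\log|F(x,y)|\ge\frac{9n}{20}h(v)-\frac n{10}\bigl(h(v)+1\bigr)\ge\frac{nh(v)}4\ge\frac{n\lambda(v)}8.\qquad∎$$

*Proof of Theorem 1.* We may assume $\varepsilon<1$. Consider the coprime solutions of $|F(x,y)|\le K^n$. We discard those with $y=0$ or $h(x/y)<4000(2+\log K)$; their number is bounded in terms of $K$. For the others, Lemma 2.2 gives
$$S(v)\ge n\lambda(v)/4000\ge n\mu/4000.\tag{2.2}$$
Put $\eta=\varepsilon/32000$ and $t^*(v)=\max_kt_k(v)$.

If $t^*(v)\le\eta S(v)$, then
$$\sum_{k\ne l}\min(t_k,t_l)\ge\sum_{k\ne l}\frac{t_kt_l}{t^*}\ge\frac{S^2-t^*S}{t^*}\ge\frac S{2\eta}\ge\frac{n\mu}{8000\eta}.$$
(A similar estimate for a sum of minima occurs in [6, Section 5].) By Lemma 2.1 there are at most $16000\eta n=\varepsilon n/2$ such numbers $v$.

If $t^*(v)>\eta S(v)$, then (2.2) shows that $v$ satisfies (1.1) with $\delta=\eta/4000$ and some root $\gamma$. As $v$ is real, we may take $\operatorname{Im}\gamma\ge0$, which leaves $r+s$ possibilities for $\gamma$. By Theorem 2 there are at most $r+s+C(\delta)$ such numbers $v$. For large $n$ the total is at most $r+s+\varepsilon n$. ∎

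**Remark.** In [4] the coprime solutions of $|F(x,y)|=b$ are reduced to the solutions of at most $n^{\omega(b)}$ equations of the same degree with right side 1, where $\omega(b)$ is the number of prime divisors of $b$. Their number, up to sign, is therefore at most $(1+o(1))\,n^{1+\omega(b)}$, uniformly in $F$ and $b$.

## 3. Approximations to conjugate numbers

This section contains the proof of Theorem 2.

The usual Thue–Siegel principle (see Bombieri [3]) excludes a second approximation when the first one is good enough. Inequality (1.1) is too weak for this when $h(v)$ is comparable to $h(\alpha)$. We therefore treat many pairs of approximations at once. We also regard the conjugates as variables, with a separate copy for each scale of heights, in the spirit of the method of Vojta and Faltings [13]. The size of the auxiliary polynomial then does not depend on $h(\alpha)$.

To construct this polynomial we need the local lemma for subspaces, due to Ambainis, Kempe and Sattath [2]. We include the proof of a simple version.

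**Lemma 3.1.** *Let $V_1,\dots,V_N$ be subspaces of a finite dimensional space $V$. Write $V_I=\bigcap_{j\in I}V_j$, with $V_\emptyset=V$. Suppose that to each index $j$ at most $\Delta$ other indices are assigned, called its neighbours, and that*
$$\dim(V_j\cap V_I)\ge(1-\kappa)\dim V_I$$
*whenever $I$ contains no neighbour of $j$. If $\Delta\ge1$ and $0\le4\kappa\Delta\le1$, then*
$$\dim(V_1\cap\dots\cap V_N)\ge(1-2\kappa)^N\dim V.$$

*Proof.* It suffices to show that $\dim(V_j\cap V_I)\ge(1-2\kappa)\dim V_I$ for all $j$ and $I$. We use induction on $|I|$. Let $I'$ be obtained from $I$ by deleting the neighbours of $j$. Putting them back one at a time and using the induction hypothesis, we get
$$\dim V_I\ge(1-2\kappa)^\Delta\dim V_{I'}\ge\tfrac12\dim V_{I'}.$$
The space $V_I/(V_j\cap V_I)$ embeds in $V_{I'}/(V_j\cap V_{I'})$, so its dimension is at most $\kappa\dim V_{I'}\le2\kappa\dim V_I$. ∎

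In what follows each variable $T$ comes with a positive integer $d_T$ which bounds the degree in $T$. The *weight* of the derivative $\prod_T(\partial/\partial T)^{a_T}$ is $\sum_Ta_T/d_T$. The *index* of a nonzero polynomial at a point is the least weight of a derivative that does not vanish there. A *divided derivative* is a derivative divided by $\prod_Ta_T!$.

**Lemma 3.2.** *Let $g\ge2$ and $0<\theta\le1$. There are integers $A,L$ with the following property. Let $2\le l\le g$, and let $P\ne0$ be a complex polynomial in $T_1,\dots,T_l$ and possibly further variables. Suppose that its degree in $T_j$ is at most $d_j$, where $d_j\ge Ld_{j+1}$ for $j<l$. Take $A$ points of $\mathbb C^l$, any two of which differ in every coordinate. Then some derivative of $P$ with respect to $T_1,\dots,T_l$, of weight at most $\theta$, remains a nonzero polynomial after a suitable one of these points is substituted.*

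*Proof.* Replacing $P$ by one of its nonzero coefficients, we may assume that there are no further variables. We use Dyson's lemma in the form given by Esnault and Viehweg [9]. It states that if the index is at least $\theta$ at $A\ge2$ such points, then
$$A\,\frac{\theta^l}{l!}\le\prod_{j=1}^l\Bigl(1+(A-2)\sum_{i>j}\frac{d_i}{d_j}\Bigr).$$
Take $A\ge3\,g!\,\theta^{-g}$ and $L=2gA$. Then the left side is at least 3, while the right side is at most $(1+1/g)^g<3$. ∎

**Lemma 3.3.** *Let $m\ge1$, $B\ge1$ and $0<\theta\le1$. There are numbers $L,\Lambda$ and a nonzero polynomial $G\in\mathbb C[X_1,\dots,X_m]$ with the following property. Let $d_0,\dots,d_m$ be positive integers with $d_{i-1}\ge Ld_i$. Let $P\ne0$ be a polynomial of degree at most $d_0$ in $X_i$ and at most $d_i$ in $Y_i$ $(1\le i\le m)$, with integer coefficients of absolute value at most $e^{Bd_0}$. If the rational numbers $v_i,w_i$ satisfy*
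$$G(v_1,\dots,v_m)\ne0,\qquad d_ih(w_i)\ge\Lambda d_0\quad(1\le i\le m),$$
*then the index of $P$ at the point $X_i=v_i$, $Y_i=w_i$ is at most $m\theta$.*

*Proof.* We use Faltings' product theorem [13], in the form of the Corollary in Evertse [11]. For the space $\mathbb P^m\times(\mathbb P^1)^m$ it provides a constant $c=c(m,\theta)$ for which the following holds.

Let $Q\ne0$ be a multihomogeneous polynomial with integer coefficients and multidegree $(D_0,\dots,D_m)$, where $D_{i-1}\ge cD_i$. Then every algebraic point at which $Q$ has index greater than $\theta$ lies in a product $W_0\times\dots\times W_m$ of irreducible subvarieties, different from the whole space. The $W_i$ have degree at most $c$, are defined over a number field of degree at most $c$, and satisfy
$$\sum_{i=0}^mD_i\,h_{\rm F}(W_i)\le c\,(D_0+\log\|Q\|).$$
Here $\|Q\|$ is the Euclidean norm of the coefficient vector and $h_{\rm F}$ is Faltings' height of a projective variety. This height is nonnegative, and for a point it is at least the Weil height. Only finitely many subvarieties of $\mathbb P^m$ have bounded degree, bounded height and a field of definition of bounded degree (see [5]).

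Take $L=c$ and $\Lambda=c(2m+B)+1$. Let $G$ be a nonzero polynomial vanishing on the affine parts of all proper subvarieties of $\mathbb P^m$ of height at most $\Lambda$ that obey the above two degree bounds.

Suppose the index of $P$ exceeds $m\theta$. Homogenize $P$ to a polynomial $Q$ of multidegree $(md_0,d_1,\dots,d_m)$. With respect to these degrees its index exceeds $\theta$, and $\log\|Q\|\le(B+m)d_0$. So our point lies in a product as above with
$$md_0\,h_{\rm F}(W_0)+\sum_{i=1}^md_i\,h_{\rm F}(W_i)<\Lambda d_0.$$
If $W_i\ne\mathbb P^1$ for some $i\ge1$, then $W_i=\{w_i\}$ and $d_ih(w_i)<\Lambda d_0$. Otherwise $W_0\ne\mathbb P^m$, and $G(v_1,\dots,v_m)=0$. Both conclusions contradict the assumptions. ∎

*Proof of Theorem 2.* We may assume $\delta\le1$. Fix a power of two $q\ge100/\delta$, and put
$$m=q^2,\qquad\tau=\frac1{16q},\qquad\theta=\frac\tau{2m},\qquad B=2^m(4m+2).$$
Then
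$$16\tau^2=\frac1{16m},\qquad\delta m\tau\ge6.\tag{3.1}$$
Take $A$ from Lemma 3.2 with $g=m+1$, take $\Lambda$ and $G$ from Lemma 3.3, and let $L\ge2$ be admissible in both lemmas. We may assume $\Lambda\ge B+20m$. All these depend on $\delta$ only, and we suppose that $n$ is large in terms of them.

Call $(v,w)$ a *close pair* if $v\ne w$ are rational, $\Lambda\le h(v)\le h(w)$, and both satisfy (1.1) with the same $\gamma$. We shall bound the size of every family of pairwise disjoint close pairs in terms of $\delta$. This suffices, since we can let $E$ consist of the numbers occurring in a maximal family and the rationals of height less than $\Lambda$.

For a close pair we have
$$e^{-h(v)-h(w)}\le|v-w|\le2e^{-\delta n\lambda(v)},$$
hence $h(w)\ge(\delta n-1)\lambda(v)$. Define the *ratio* of the pair as the power of two $R$ for which
$$R\lambda(v)\le h(w)<2R\lambda(v).$$
Since $n$ is large, $R\ge L$.

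If a family of disjoint close pairs is large enough in terms of $\delta$, then it contains either

(a) $A+m$ pairs with the same ratio $R$, or

(b) a sequence of $m(1+\deg G)$ pairs in which each ratio is at least $L$ times the previous one.

We derive a contradiction in both cases.

In case (b), split the sequence into $m$ consecutive groups of size $1+\deg G$. A nonzero polynomial cannot vanish on a product of sets that are each larger than its degree. So we can choose a pair $(v_i,w_i)$ from the $i$-th group in such a way that $G(v_1,\dots,v_m)\ne0$. Let $R_i$ be its ratio. In case (a) we put $R_1=\dots=R_m=R$, and the pairs $(v_i,w_i)$ will be chosen later.

Put $d=R_m/\tau$ and $d_i=d/R_i$. Then $\tau d$ and all $\tau d_i$ are positive integers. With $\lambda_i=\lambda(v_i)$ we shall have in both cases
$$d\lambda_i\le d_ih(w_i)<2d\lambda_i.\tag{3.2}$$

*The auxiliary polynomial.* For $1\le i,k\le m$ we introduce variables $X_i,Z_k$ with degree bound $d$, and variables $Y_i,Z_{ki}$ with degree bound $d_i$. In case (a) the symbols $Z_{k1},\dots,Z_{km}$ all stand for one variable. We call $Z_k,Z_{k1},\dots,Z_{km}$ the $k$-th *block*. In both cases the degree bounds within a block decrease by factors of at least $L$, so their sum is at most $2d$. Hence
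$$\sum_Td_T\le4md.\tag{3.3}$$
Let $V$ be the space of rational polynomials of degree less than $d_T$ in each variable $T$. For $t=\tau$ and $t=2\tau$ consider the ideals
$$J_{ki}(t)=\bigl((X_i-Z_k)^{td},\ (Y_i-Z_{ki})^{td_i}\bigr),$$
and put $V_{ki}=V\cap J_{ki}(2\tau)$.

A polynomial of $V$ lies in $V_{ki}$ exactly when its divided derivatives of order $a<2\tau d$ in $X_i$ and $b<2\tau d_i$ in $Y_i$ vanish identically under the substitution $X_i=Z_k$, $Y_i=Z_{ki}$. These are linear equations with integer coefficients of absolute value at most $4^d$.

Write $V=U\otimes U'$, where $U$ consists of the polynomials of $V$ in the four variables $X_i,Y_i,Z_k,Z_{ki}$, and $U'$ of those in the remaining variables. Then $V_{ki}=U_0\otimes U'$ for a subspace $U_0$ of $U$. For an element of $U$, each substitution above gives a polynomial of degree less than $2d$ in $Z_k$ and less than $2d_i$ in $Z_{ki}$. So by (3.1) the codimension of $U_0$ is at most
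$$2\tau d\cdot2\tau d_i\cdot2d\cdot2d_i=\frac{\dim U}{16m}.$$
If $k'\ne k$ and $i'\ne i$, the definition of $V_{k'i'}$ involves none of these four variables. Any intersection of such spaces therefore has the form $U\otimes U''$, and it meets $V_{ki}$ in $U_0\otimes U''$. Thus Lemma 3.1 applies with $\kappa=1/(16m)$ and $\Delta=2m$, and it gives
$$\dim\bigcap_{k,i}V_{ki}\ge\Bigl(1-\frac1{8m}\Bigr)^{m^2}\dim V\ge2^{-m}\dim V.$$
(Simply adding the $m^2$ codimensions would require $\tau=O(1/m)$, whereas we need $m\tau$ to be large.)

We apply Siegel's lemma to a maximal independent subset of our equations. It yields a nonzero polynomial $\Phi\in\bigcap V_{ki}$ with integer coefficients of absolute value at most
$$(4^d\dim V)^{2^m}\le e^{Bd},$$
where we used (3.3).

*A nonvanishing derivative.* We first find a derivative of $\Phi$ with respect to the $X_i,Y_i$, of weight at most $m\theta$, which remains a nonzero polynomial after substituting $X_i=v_i$, $Y_i=w_i$ for all $i$. In case (b), regard $\Phi$ as a polynomial in the variables of the blocks and apply Lemma 3.3, with $d_0=d$, to a nonzero coefficient. Its height condition follows from (3.2) and $\lambda_i\ge\Lambda$. In case (a), apply Lemma 3.2 successively to $(X_1,Y_1),\dots,(X_m,Y_m)$, each time with $A$ pairs not selected before. This determines the pairs $(v_i,w_i)$.

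Next we apply Lemma 3.2 successively to the $m$ blocks. For the $k$-th block we use the points $(\beta,\dots,\beta)$, where $\beta$ runs over $A$ conjugates of $\alpha$ not selected before. This is possible as $n\ge A+m$.

In this way we obtain distinct conjugates $\beta_1,\dots,\beta_m$ and a divided derivative $\Psi$ of $\Phi$, of weight at most $2m\theta=\tau$, such that
$$\xi=\Psi(\mathbf z)\ne0.$$
Here $\mathbf z=(z_T)$ is the point $X_i=v_i$, $Y_i=w_i$, $Z_k=Z_{ki}=\beta_k$. The polynomial $\Psi$ has integer coefficients. We have differentiated at most $\tau d$ times in $X_i,Z_k$ together, and at most $\tau d_i$ times in $Y_i,Z_{ki}$ together. Therefore
$$\Psi\in J_{ki}(\tau)\quad\text{for all }k,i.\tag{3.4}$$

*The product formula.* Let $\gamma_i$ be the conjugate belonging to the pair $(v_i,w_i)$. Let $\Gamma$ be the Galois group over $\mathbb Q$ of the subfield of $\mathbb C$ generated by the conjugates of $\alpha$. For $\sigma\in\Gamma$ put
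$$I_\sigma=\{i:\ \gamma_i=\sigma\beta_k\text{ for some }k\}.$$
The group $\Gamma$ is transitive on the conjugates and the $\beta_k$ are distinct. Hence each $i$ belongs to $I_\sigma$ for exactly $(m/n)|\Gamma|$ elements $\sigma$.

Fix $\sigma$, and let $\mathbf z'$ be obtained from $\sigma\mathbf z$ by replacing both $v_i$ and $w_i$ by $\gamma_i$ for every $i\in I_\sigma$. Taylor's formula gives
$$\sigma\xi=\sum_{\mathbf a,\mathbf b}\Psi_{\mathbf a,\mathbf b}(\mathbf z')\prod_{i\in I_\sigma}(v_i-\gamma_i)^{a_i}(w_i-\gamma_i)^{b_i},\tag{3.5}$$
where the $\Psi_{\mathbf a,\mathbf b}$ are the divided derivatives with respect to $X_i,Y_i$ $(i\in I_\sigma)$.

For each $i\in I_\sigma$ there is a $k$ such that $\mathbf z'$ satisfies $X_i=Z_k$ and $Y_i=Z_{ki}$. By (3.4), in a nonzero term of (3.5) every $i\in I_\sigma$ has $a_i\ge\tau d$ or $b_i\ge\tau d_i$. In either case (1.1) and (3.2) give
$$|v_i-\gamma_i|^{a_i}|w_i-\gamma_i|^{b_i}\le e^{-\delta n\tau d\lambda_i}.$$

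By (3.3), the sum (3.5) has at most $2^{4md}$ terms. Each $\Psi_{\mathbf a,\mathbf b}$ has at most $2^{4md}$ monomials, with coefficients of absolute value at most $2^{8md}e^{Bd}$. Also $\max(1,|z'_T|)\le2\max(1,|\sigma z_T|)$, because no coordinate was moved by more than 1. Since $\Lambda\ge B+20m$, we conclude that
$$\log|\sigma\xi|\le\Lambda d+\sum_Td_T\log^+|\sigma z_T|-\delta n\tau d\sum_{i\in I_\sigma}\lambda_i.\tag{3.6}$$
At every non-archimedean place $\nu$ we have $\log|\xi|_\nu\le\sum_Td_T\log^+|z_T|_\nu$. We average (3.6) over $\Gamma$ and apply the product formula to $\xi\ne0$. This gives
$$\delta m\tau d\sum_{i=1}^m\lambda_i\le\Lambda d+\sum_Td_Th(z_T).\tag{3.7}$$
By (3.2),
$$\sum_Td_Th(z_T)\le2md\,h(\alpha)+\sum_{i=1}^m\bigl(d\,h(v_i)+2d\lambda_i\bigr)\le4d\sum_{i=1}^m\lambda_i.$$
As $\Lambda\le\lambda_1$, inequality (3.7) yields $\delta m\tau\le5$, contrary to (3.1). ∎

**Remark.** The set $E$ cannot be omitted. Let $\delta<1$, and let the integer $a$ be large in terms of $n$ and $\delta$. The polynomial $x^n-ax+1$ is irreducible by Perron's criterion, applied to its reciprocal. It has a root $\gamma$ with $\gamma-1/a\sim a^{-n-1}$ and $nh(\gamma)\sim\log a$. Both $v=0$ and $v=1/a$ satisfy (1.1) with this $\gamma$.

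## 4. The case of a non-real root

It remains to prove Theorem 3.

We use Skolem's $p$-adic method [15]. As in Coleman [8], the zeros of a function are counted by means of the zeros of its derivative. Following Stoll [16], we choose the function separately in each residue class. For general affine curves the method has been developed by Leonhardt and Lüdtke [14]. In our situation a solution is never congruent to a root of $F$, so $p$ can be chosen without regard to the discriminant.

We may assume that there is a solution. After a unimodular substitution and a change of sign we then have
$$F=\ell_1\cdots\ell_n,\qquad\ell_k(x,y)=x-\alpha_ky,$$
with algebraic integers $\alpha_k$. We take them in a finite extension $\Omega$ of $\mathbb Q_p$, with ring of integers $\mathcal O$. In this section $\log$ is the $p$-adic logarithm. Put $\rho=r+s-1$.

For a solution $\mathbf x$ the numbers $\ell_k(\mathbf x)$ are the conjugates of a unit of $\mathbb Q(\alpha_1)$. By Dirichlet's unit theorem the vectors $(\log\ell_k(\mathbf x))_k$ span a space of dimension at most $\rho$. Let $W$ be the space of those $c\in\Omega^n$ for which
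$$\sum_kc_k=0,\qquad\sum_kc_k\log\ell_k(\mathbf x)=0\quad\text{for every solution }\mathbf x.\tag{4.1}$$
Then $\dim W\ge n-1-\rho=s\ge1$.

For $c\in W$ define a homogeneous polynomial $g_c$ of degree $n-2$ by $yg_c=\sum_kc_kF/\ell_k$. The map $c\mapsto g_c$ is linear and injective. We have the identity
$$\sum_kc_k\frac{\ell_k(\mathbf u)}{\ell_k(\mathbf x)}=\det(\mathbf u,\mathbf x)\,\frac{g_c(\mathbf x)}{F(\mathbf x)},\tag{4.2}$$
since both sides are linear in $\mathbf u$ and they agree for $\mathbf u=\mathbf x$ and for $\mathbf u=(1,0)$.

The reductions of those $g_c$ that have coefficients in $\mathcal O$ form a space $\overline W$ of dimension $\dim W$ over the residue field. For $P\in\mathbb P^1(\mathbb F_p)$ let $n_P$ be the least order of vanishing at $P$ of a nonzero element of $\overline W$. All elements of $\overline W$ have a common factor of degree $\sum n_P$. Hence $\dim W\le n-1-\sum n_P$, and so
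$$\sum_Pn_P\le\rho.\tag{4.3}$$

**Lemma 4.1.** *Up to sign, at most $1+n_P(p-1)/(p-2)$ solutions reduce to $P$.*

*Proof.* Let $\mathbf x$ be such a solution, and take $\mathbf u\in\mathbb Z^2$ with $\det(\mathbf u,\mathbf x)=1$. Choose $c\in W$ so that $g_c$ has coefficients in $\mathcal O$ and its reduction vanishes at $P$ to order exactly $n_P$. The numbers $\omega_k=\ell_k(\mathbf u)/\ell_k(\mathbf x)$ lie in $\mathcal O$. Put
$$\varphi(z)=\sum_kc_k\log(1+\omega_kz).$$
Every solution reducing to $P$ has the form $a\mathbf x+b\mathbf u$ with $p\nmid a$ and $p\mid b$, and then (4.1) gives $\varphi(b/a)=0$. The number $b/a$ determines the solution up to sign. It is thus enough to count the zeros of $\varphi(pt)$ with $t\in\mathbb Z_p$.

We have $\varphi(0)=0$, and by (4.2)
$$\varphi'(z)=\frac{g_c(\mathbf x+z\mathbf u)}{F(\mathbf x+z\mathbf u)}=\sum_{j\ge0}b_jz^j.$$
Since $F(\mathbf x)=\pm1$, all $b_j$ lie in $\mathcal O$ and $b_{n_P}$ is a unit. The coefficient of $t^{j+1}$ in $\varphi(pt)$ is $b_jp^{j+1}/(j+1)$. Normalize the valuation so that $p$ has valuation 1. For $j=n_P$ the coefficient has valuation at most $n_P+1$. For every $j$ its valuation is at least $j+1-j/(p-1)$, which exceeds $n_P+1$ when $j>n_P(p-1)/(p-2)$.

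By Strassmann's theorem, the number of zeros does not exceed the largest exponent whose coefficient has minimal valuation. The lemma follows. ∎

*Proof of Theorem 3.* Summing over the $p+1$ points $P$ and using (4.3), we get
$$N(F)\le p+1+\rho\,\frac{p-1}{p-2}=r+s+p+\frac{r+s-1}{p-2}.$$
For the second assertion take a prime $p$ between $\sqrt n+2$ and $2\sqrt n+4$. ∎

**Remark.** If $s=0$, the unit rank is $n-1$ and nothing forces $W$ to be nonzero. Thus this argument does not reach the totally real forms, for which the main term in Theorem 1 is largest.
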